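# Gromov's filling area conjecture is locally true and stably false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isometric filling of the circle of length $2\pi$ that is sufficiently Gromov–Hausdorff close to the hemisphere has area at least $2\pi$, with equality only for the hemisphere. No assumption is made on genus, orientability, curvature or the geometry near the boundary. In contrast, for all large $N$ we construct Riemannian surfaces that fill $N$ copies of the circle and have area less than $2\pi N$. Hence the filling area conjecture is false with rational or real coefficients, as is its analogue for every round sphere, and the hemisphere cannot be calibrated. This answers two questions of Züst.

## 1. Introduction

Let $H$ be the closed upper hemisphere of the unit sphere $S^2$, let $S^1=\mathbb R/2\pi\mathbb Z$ be its boundary, and write $|pq|$ for spherical distance. An *isometric filling* is a compact connected Riemannian surface $M$ with $\partial M=S^1$ and $d_M(\alpha,\beta)=|\alpha\beta|$ for all $\alpha,\beta\in S^1$. Gromov [G] conjectured that every orientable isometric filling has area at least $2\pi$.

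The injective hull $E(S^1)$ is the space of 1-Lipschitz functions $f:S^1\to\mathbb R$ with $f(\alpha)+f(\alpha+\pi)=\pi$, equipped with the supremum metric. The map $p\mapsto(\alpha\mapsto|p\alpha|)$ embeds $H$ isometrically in $E(S^1)$; see [Z1, §2.3].

### Previous results

The inequality is known for discs (Gromov, using Pu's inequality [P]; see also Ivanov [I]), for orientable genus one (Bangert, Croke, Ivanov and Katz [BCIK]), and for Möbius bands (Cossarini [C]).

For arbitrary topology, Chen, Li and Zhong [CLZ] proved the lower bound $14\zeta(3)/\pi\approx5.357$, and $5.401$ in the orientable case. Züst [Z2] improved this to $11\pi^2/20\approx 5.428$, and to more than $5.5$ by linear programming.

Near the hemisphere, the best result is due to Züst [Z1, Theorem 1.2]. It concerns oriented surfaces, or real rectifiable currents, that agree with $H$ on a fixed boundary collar and lie within distance $h$ of $H$. Their area is at least $2\pi-Ch^\xi$ for each $\xi\in(1,2)$, where $C$ depends on $\xi$ and the collar. For currents, area means the inscribed Riemannian mass $\mathbf M_{\rm ir}$. This is the largest Finsler mass; it equals volume on Riemannian manifolds and does not increase under 1-Lipschitz maps [Z1, §2.1].

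Züst asked whether every real rectifiable current bounding $S^1$ has $\mathbf M_{\rm ir}\ge2\pi$ [Z1, Question 1]. He also asked whether his finite-dimensional calibrations give bounds approaching $2\pi$ [Z2, Question 1.1].

### New results

**Theorem A.** *There is an absolute constant $\delta>0$ with the following property. Let $X$ be a metric space containing $H$ isometrically, and let $M$ be an isometric filling, orientable or not. Suppose that a 1-Lipschitz map $\Phi:M\to X$ is the identity on $S^1$ and has image in the $\delta$-neighbourhood of $H$. Then $\operatorname{Area}(M)\ge2\pi$, with equality only if $M$ is isometric to $H$.*

*The same conclusion holds for every isometric filling in a fixed Gromov–Hausdorff neighbourhood of $H$.*

For surfaces, this removes the error term, the collar condition and the orientability assumption from Züst's theorem.

**Theorem B.** *There are $c,C,r>0$ with the following property. For every sufficiently small $\varepsilon>0$ and every $N\ge N(\varepsilon)$, there exist a compact connected oriented smooth Riemannian surface $M$ and a 1-Lipschitz map $\Phi:M\to E(S^1)$ such that:*

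1. *$M$ has $N$ boundary circles, each mapped isometrically and with positive orientation onto $S^1$;*
2. *$\Phi(M)$ lies in the $C\varepsilon$-neighbourhood of $H$, and the part of $M$ mapped within distance $r$ of $S^1$ consists of $N$ copies of the $r$-collar of $H$;*
3. *$\operatorname{Area}(M)\le N(2\pi-c\varepsilon^2)$.*

**Corollary C.**

1. *There is a rectifiable current $T$ in $E(S^1)$ with rational multiplicities, $\partial T=[\![S^1]\!]$ and $\mathbf M_{\rm ir}(T)<2\pi$. Both questions of Züst have negative answers.*
2. *For every $n\ge1$, the round sphere $S^n$, embedded in $L^\infty(S^n)$ by distance functions, bounds a rational Lipschitz chain with $\mathbf M_{\rm ir}<\frac12\operatorname{vol}(S^{n+1})$.*
3. *Every spherical cap of radius slightly less than $\pi/2$ fails to be stably minimizing: for some $N$, the $N$-fold boundary has a filling of area less than $N$ times that of the cap.*

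Burago and Ivanov [BI2, §1.1] name two general methods for proving filling minimality, calibrations and area non-increasing projections, and observe that both imply stable minimality. By Theorem B, neither can prove Gromov's conjecture. Failure of stable minimality was known for Holmes–Thompson area in normed spaces [BI1]; the examples here are Riemannian.

Gromov's original conjecture remains open for fillings far from the hemisphere. Theorem A shows that an argument which uses multiplicity one can succeed where no calibration exists.

Sections 2 and 3 are independent, and each has its own notation.

## 2. Proof of Theorem A

Assume that $\operatorname{Area}(M)\le2\pi$. We show that $M$ is isometric to $H$ if $\delta$ is small.

As in Pu's proof, we average over great circles. The uniformizing map is replaced by a map to $S^2$ that almost minimizes energy under a constraint. Up to small errors, the cross term in the resulting inequality is a first variation of energy in a direction allowed by the constraint.

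### 2.1. Doubling

Glue two copies of $M$ along the antipodal map of $S^1$. The result is a closed connected surface $\Sigma$ of area at most $4\pi$. Exchanging the copies gives a free isometric involution $\tau$. In boundary normal coordinates, $\tau$ is smooth and the metric has Lipschitz coefficients.

Glue two copies of $X$ in the same way to obtain a metric space $\widehat X$. It contains the round $S^2$ isometrically, and $\Phi$ extends to an equivariant 1-Lipschitz map $\Sigma\to\widehat X$. Put
$$d(x,y)=\min\{\pi,\ d_{\widehat X}(\Phi x,\Phi y)\}.$$
Each function $d(x,\cdot)$ is 1-Lipschitz. Since $d_X(z,\alpha)+d_X(z,\alpha+\pi)\ge\pi$ for all $z\in X$ and $\alpha\in S^1$,
$$d(x,\tau x)=\pi.\tag{2.1}$$

Call a map $P:\Sigma\to\mathbb R^3$ *odd* if $P\circ\tau=-P$. For a Lipschitz map $P:\Sigma\to S^2$, let $\lambda_1\ge\lambda_2$ be the singular values of $dP$, and put
$$e=\tfrac12|dP|^2=\tfrac12(\lambda_1^2+\lambda_2^2),\qquad J=\lambda_1\lambda_2,\qquad\mathcal E(P)=\int_\Sigma e.$$
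Every odd Lipschitz map to $S^2$ is a limit of smooth odd maps, both uniformly and in $W^{1,2}$: smooth it, take the odd part, and normalize.

In this section, $C$ and the constants implicit in $O(\cdot)$ are absolute.

**Lemma 1.** (a) *Every regular value of a smooth odd map $P:\Sigma\to S^2$ has an odd number of preimages. Hence every odd Lipschitz map $\Sigma\to S^2$ has energy at least $4\pi$.*

(b) *There is an odd Lipschitz map $P_0:\Sigma\to S^2$ with $\mathcal E(P_0)\le4\pi+C\delta$ and $d(x,y)=|P_0x\,P_0y|+O(\delta)$ for all $x,y$.*

*Proof.* (a) The parity does not depend on the regular value $q$, so assume $\pm q\notin P(\partial M)$. By oddness, $\#P^{-1}(q)$ equals the number of zeros in $M$ of the projection of $P$ to the plane $q^\perp$. Modulo 2, this is the winding number of that projection along $\partial M$. An odd loop has odd winding number. The energy bound follows from $e\ge J$ and approximation.

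(b) For $p\in S^2$ put $f_p(x)=d_{\widehat X}(p,\Phi x)$, and define the odd map
$$Q(x)=\frac3{4\pi}\int_{S^2}\cos f_p(x)\;p\,dp.$$
If $q\in S^2$ is within $\delta$ of $\Phi x$, then $Q(x)=q+O(\delta)$. Thus $P_0=Q/|Q|$ satisfies $d_{\widehat X}(\Phi x,P_0x)\le C\delta$, which gives the distance estimate.

Write $p=\cos r\,P_0x+\sin r\,\theta$, where $\theta$ is a unit tangent vector at $P_0x$. Almost everywhere,
$$dP_0=-\frac3{4\pi}\int\sin^2r\;\theta\otimes df_p\,dp+O(\delta).$$
Since $|df_p|\le1$, the inner product of the main term with any linear map $L:T_x\Sigma\to T_{P_0x}S^2$ is at most
$$\frac3{4\pi}\int\sin^2r\,|L^*\theta|\,dp\le\sqrt2\,|L|.$$
Hence $\frac12|dP_0|^2\le1+C\delta$. ∎

### 2.2. An almost minimizing map

We will choose small absolute constants $a,\ell,h,\delta$ in this order, with $\delta\le h$. Constants $C_a$ and $C_{a,\ell}$ depend only on the indicated parameters.

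Let $\mathcal P$ be the class of odd Lipschitz maps $P:\Sigma\to S^2$ such that
$$\max_{x,y}|Px\cdot Py-P_0x\cdot P_0y|<h.$$
Given $0<\nu\le\delta$, fix a smooth $P\in\mathcal P$ with $\mathcal E(P)\le\inf_{\mathcal P}\mathcal E+\nu$. Since $P_0\in\mathcal P$, the excess $D=\mathcal E(P)-4\pi$ satisfies
$$0\le D\le C\delta.\tag{2.2}$$
By the area formula,
$$D=\int_\Sigma(e-J)+\int_{S^2}\big(\#P^{-1}(q)-1\big)\,dq.$$

Let $U\subset S^2$ be the set of regular values that have exactly one preimage, at which moreover $e<2J$. This set is open and symmetric. Put $\Omega=P^{-1}(U)$ and $B=\Sigma\setminus\Omega$. Define $\kappa=\lambda_1-\lambda_2$ on $\Omega$ and $\kappa=|dP|$ on $B$.

Where $e\ge2J$ we have $e\le2(e-J)$. A regular value with more than one preimage has at least three. Splitting $B$ accordingly gives
$$\int_Be\le3D,\qquad\operatorname{Area}(S^2\setminus U)\le3D,\qquad\int_\Sigma\kappa^2\le8D.\tag{2.3}$$

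Choose a Borel section $p\mapsto\tilde p\in P^{-1}(p)$, and set
$$r_p(x)=|p\,Px|,\qquad v_p(x)=d(\tilde p,x)-r_p(x),\qquad\mathcal V=\int_{S^2}\int_{S^2}|v_p(\tilde q)|\,dp\,dq.$$
By (2.1), $v_p(\tilde p)=v_p(\tau\tilde p)=0$.

**Lemma 2.** *There is $R\in O(3)$ such that $P_1=RP_0$ satisfies*
$$|P_1-P|\le Ch,\qquad\int_{S^2}|P_1\tilde p-p|\,dp\le C(\mathcal V+\delta).$$
*In particular, $|v_p|\le Ch$ everywhere.*

*Proof.* Let $\beta$ be the mean of $|P_0\tilde p\cdot P_0\tilde q-p\cdot q|$ over $S^2\times S^2$. Then $\beta\le h$, and Lemma 1(b) gives $\beta\le C(\mathcal V+\delta)$. Define a linear map of $\mathbb R^3$ by
$$L\xi=\frac3{4\pi}\int(P_0\tilde q\cdot\xi)\,q\,dq.$$
Since $\xi=\frac3{4\pi}\int(q\cdot\xi)\,q\,dq$, we have $|LP_0x-Px|\le3h$ and $\int|LP_0\tilde p-p|\,dp\le C\beta$. Therefore
$$LL^*=\frac3{4\pi}\int(LP_0\tilde q)\otimes q\,dq=I+O(\beta).$$
The orthogonal polar factor $R$ of $L$ satisfies $R=L+O(\beta)$, which proves both estimates. The last assertion follows from
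$$v_p(x)=|P_1\tilde p\,P_1x|-|p\,Px|+O(\delta).\tag{2.4}$$
∎

Put $\rho(r)=1/(2\pi^2\sin r)$. Let $\theta_p$ be the gradient of $q\mapsto|pq|$ at $q=Px$, so that $dr_p=\theta_p\cdot dP$. For fixed $x$, the measure $\rho(r_p)\,dp$ is a probability measure. Under it, $r_p$ and $\theta_p$ are independent and uniformly distributed on $[0,\pi]$ and on the unit tangent circle. In particular, $\int\rho\,|dr_p|^2dp=e$.

Write $\iint$ for integration over $(x,p)\in\Sigma\times S^2$, with functions of $r$ evaluated at $r_p(x)$. Define
$$G=\iint\rho\,|dv_p|^2,\qquad T=\iint\rho\,\langle dr_p,dv_p\rangle.$$
Integrating $|dr_p+dv_p|^2\le1$ against $\rho$ gives $\mathcal E(P)+2T+G\le\operatorname{Area}(\Sigma)\le4\pi$. Thus
$$D+G\le-2T.\tag{2.5}$$

### 2.3. Slicing along meridians

Fix a regular value $p$. Let $\psi$ denote longitude about the axis through $p$, and also its pullback by $P$. Let $m_\psi$ be the corresponding meridian from $p$ to $-p$.

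For almost every $\psi$, the set $P^{-1}(m_\psi)$ is a compact 1-manifold with boundary $P^{-1}\{\pm p\}$. Because $\#P^{-1}(p)$ is odd, some component $\Gamma_{p,\psi}$ is an arc from $P^{-1}(p)$ to $P^{-1}(-p)$. This arc maps onto $m_\psi$. For each $q\in m_\psi\cap U$ it therefore passes through $\tilde q$, with $r_p<|pq|$ before that point and $r_p>|pq|$ after it.

The coarea formula gives, for every Borel function $u\ge0$,
$$\int_0^{2\pi}\!\!\int_{\Gamma_{p,\psi}}u\,ds\,d\psi\le\int_\Sigma\frac{u\,|dP|}{\sin r_p}.\tag{2.6}$$

**Lemma 3.** *Let $w:[0,\pi]\to[0,1]$ be smooth with $\int|w'|\le2$, and put $\bar w=\frac1\pi\int_0^\pi w$. Then*
$$\left|\iint\rho\,\big(w\langle dr_p,dv_p\rangle+w'v_p\,e\big)\right|\le ChD+C\sqrt{\bar wDG}.$$

*Proof.* Let $F=w(r_p)v_p$. The integral of $dF$ along $\Gamma_{p,\psi}$ is $O(h)$. If $p\in U$, it is zero, because the endpoints are then $\tilde p$ and $\tau\tilde p$.

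Integrate over $\psi$. The parts of the arcs in $\Omega$ contribute $\int_\Omega dF\wedge d\psi$, where $\Omega$ is oriented by $P$. By (2.6), the parts in $B$ contribute at most $\int_B|dF||dP|/\sin r_p$ in absolute value.

On $\Omega$, diagonalizing $dP$ shows that
$$|\sin r_p\,d\psi-*dr_p|=\kappa,\qquad \sin r_p\,dr_p\wedge d\psi=J\,dA,\qquad e-J=\tfrac12\kappa^2.$$
On $B$ we have $|dr_p|\le|dP|=\kappa$ and $e=\kappa^2/2$. Consequently,
$$\left|\int_\Sigma\rho\,\big(w\langle dr_p,dv_p\rangle+w'v_pe\big)\right|\le Ch\,\mathbf 1_{p\notin U}+C\int_\Sigma\rho\,\big(w\kappa|dv_p|+h|w'|\kappa^2\big).$$
Integrate over $p$ and apply (2.3) and Cauchy–Schwarz, using $\int\rho\,w^2dp\le\bar w$ and $\int\rho\,|w'|\,dp\le1$. ∎

Taking $w=1$ and using (2.5) gives $G\le CD\le C\delta$.

If $p\in U$ and $q\in m_\psi\cap U$, then $|v_p(\tilde q)|\le\int_{\Gamma_{p,\psi}}|dv_p|\,ds$. Pairs $(p,q)\notin U\times U$ contribute at most $ChD$ to $\mathcal V$. Hence (2.6) yields
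$$\mathcal V\le ChD+C\iint\rho\,|dv_p||dP|\le C\sqrt\delta.\tag{2.7}$$

We also need a Poincaré inequality. For a function $F$ on $\Sigma$, put $\bar F(q)=F(\tilde q)$. Let $F^\ell$ be the convolution of $\bar F$ on $S^2$ with a fixed smooth radial probability kernel, supported in radius $\ell$ and bounded by $C\ell^{-2}$.

**Lemma 4.** *If $F$ is Lipschitz and $F=O(h)$, then*
$$\int_\Sigma|F-F^\ell\circ P|^2\,e\le C(\ell^2+h)\Big(D+\int_\Sigma|dF|^2\Big).$$

*Proof.* By (2.3), the inequality $e<2J$ on $\Omega$, and Jensen's inequality, the left side is at most
$$Ch^2D+C\ell^{-2}\int_{\{p,q\in U,\ |pq|<\ell\}}|\bar F(p)-\bar F(q)|^2\,dp\,dq.\tag{2.8}$$
Let $u=|\nabla\bar F|$ on $U$ and $u=0$ elsewhere. The map $P|_\Omega$ has bounded dilatation, so $\int_{S^2}u^2\le C\int_\Sigma|dF|^2$.

For $p,q$ as in (2.8) with $q\in m_\psi$, follow $\Gamma_{p,\psi}$ from $\tilde p$ to $\tilde q$. This gives $|\bar F(p)-\bar F(q)|\le I_1+I_2$, where
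$$I_1(p,\psi)=\int_0^\ell u(m_\psi(s))\,ds,\qquad I_2(p,\psi)=\int_{\Gamma_{p,\psi}\cap B}|dF|\,ds.$$
Since also $F=O(h)$, we get $|\bar F(p)-\bar F(q)|^2\le C(I_1^2+hI_2)$. In polar coordinates, the second term of (2.8) is thus at most $C\int(I_1^2+hI_2)\,d\psi\,dp$.

Cauchy–Schwarz and invariance of $d\psi\,dp$ under the geodesic flow give $\int I_1^2\,d\psi\,dp\le2\pi\ell^2\int u^2$. By (2.6) and (2.3),
$$\int I_2\,d\psi\,dp\le C\int_B|dF||dP|\le C\Big(D+\int_\Sigma|dF|^2\Big).$$
∎

### 2.4. The cross term is almost a first variation

Fix a smooth $w$ that equals $1$ on $[0,a]\cup[\pi-a,\pi]$, equals $0$ on $[2a,\pi-2a]$, and is monotone on the two remaining intervals. Then $\bar w\le2a$. With $r=|p\,\cdot|$, define smooth vector fields on $S^2$ by
$$V_p=(1-w(r))\,\rho(r)\,\nabla r.$$
They satisfy $\operatorname{div}V_p=-w'\rho$.

For a vector field $V$ on $S^2$, let $\mathcal KV$ be the trace-free symmetric part of $\nabla V$. Let $\sigma$ be the trace-free part of $dP\,(dP)^*$. Then $|\sigma|\le C\kappa\sqrt e$, and
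$$\langle dP,d(V\circ P)\rangle=e\,(\operatorname{div}V)\circ P+\langle(\mathcal KV)\circ P,\sigma\rangle.\tag{2.9}$$

Set
$$Y(x)=\int v_p(x)\,V_p(Px)\,dp,\qquad S(x)=\int v_p(x)\,\mathcal KV_p(Px)\,dp.$$
Differentiating $Y$ and using (2.9), we obtain
$$\int_\Sigma\langle dP,dY\rangle=T-\iint\rho\,\big(w\langle dr_p,dv_p\rangle+w'v_pe\big)+\int_\Sigma\langle S,\sigma\rangle.\tag{2.10}$$
Lemma 3 controls the middle term. To treat the last term, define a smooth trace-free symmetric tensor on $S^2$ by
$$S_\ell(q)=\int v_p^\ell(q)\,\mathcal KV_p(q)\,dp.$$
Since $\rho\ge1/(2\pi^2)$, we have $\iint|dv_p|^2\le CG$. Lemma 4, (2.3) and Cauchy–Schwarz therefore give
$$\left|\int_\Sigma\langle S-S_\ell\circ P,\sigma\rangle\right|\le C_a(\ell+\sqrt h)(D+G).\tag{2.11}$$

The operator $\mathcal K$ is the $\bar\partial$-operator of the tangent bundle of $S^2$. It is surjective, because $S^2$ has no nonzero holomorphic quadratic differentials. By the Schauder estimate and (2.7), there is a vector field $Z$ with
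$$\mathcal KZ=S_\ell,\qquad\|Z\|_{C^1}\le C\|S_\ell\|_{C^1}\le C_{a,\ell}\mathcal V\le C_{a,\ell}\sqrt\delta.$$
The measure $P_*(e\,dA)$ is the area measure of $S^2$ plus a nonnegative measure of mass $D$. Also $\int_{S^2}\operatorname{div}Z=0$. Thus (2.9) implies
$$\left|\int_\Sigma\langle S_\ell\circ P,\sigma\rangle-\int_\Sigma\langle dP,d(Z\circ P)\rangle\right|\le C_{a,\ell}\sqrt\delta\,D.\tag{2.12}$$

Let $W$ be the odd part of $Y-Z\circ P$. It is Lipschitz and pointwise orthogonal to $P$. Since $P$ is odd, taking the odd part does not change the integrated pairing with $dP$. Lemma 3 and (2.10)–(2.12) now give
$$\left|T-\int_\Sigma\langle dP,dW\rangle\right|\le\Big(C\sqrt a+C_a(\ell+\sqrt h)+C_{a,\ell}\sqrt\delta\Big)(D+G)\le\tfrac14(D+G),\tag{2.13}$$
when the parameters are chosen small enough in the stated order.

### 2.5. The variation is admissible

Put $\xi=P_1-P$. This map is odd, $|\xi|\le Ch$, and $\xi\cdot P=O(h^2)$. Where $a\le r_p(x)\le\pi-a$, formula (2.4) and Taylor's theorem give
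$$|v_p(x)-\theta_p\cdot\xi(x)|\le C_ah^2+C\delta+|P_1\tilde p-p|.$$
Insert this into the definition of $Y$, and use Lemma 2, (2.7) and the bound on $Z$. We get
$$|W-\mu\xi|\le\eta,\qquad\text{where}\quad\mu=\tfrac12(1-\bar w)\in[\tfrac14,\tfrac12],\quad\eta=C_ah^2+C_{a,\ell}\sqrt\delta.$$
We may assume $\eta\ge h^2$. Choosing $h$ and then $\delta$ small makes $\eta/h$ as small as we wish.

For $0\le t\le1$, consider the odd map
$$P^t=\frac{P+tW}{|P+tW|}=P+t\mu\xi+O(t\eta).$$
Since $P+\xi=RP_0$,
$$P^tx\cdot P^ty-P_0x\cdot P_0y=(1-t\mu)\,(Px\cdot Py-P_0x\cdot P_0y)+O(t\eta).$$
Hence $P^t\in\mathcal P$ once $\eta/h$ is small. This completes the choice of $a,\ell,h,\delta$. None of them depends on $M$, $X$ or $\nu$.

Radial projection onto $S^2$ is 1-Lipschitz outside the unit ball, and $|P+tW|\ge1$. Therefore
$$\mathcal E(P)-\nu\le\mathcal E(P^t)\le\mathcal E(P)+t\int_\Sigma\langle dP,dW\rangle+\frac{t^2}2\int_\Sigma|dW|^2.$$
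The last integral is at most $C_{a,\ell}$, because $|dv_p|\le1+|dP|$. Taking $t=\sqrt\nu$ gives $\int\langle dP,dW\rangle\ge-C_{a,\ell}\sqrt\nu$. Together with (2.5) and (2.13), this proves
$$D+G\le C_{a,\ell}\sqrt\nu.\tag{2.14}$$

### 2.6. Conclusion

Fix $s>0$. At a point where $\lambda_1\ge1+s$, we have
$$|dv_p|\ge|\theta_p\cdot dP|-1\ge\tfrac12(\lambda_1-1)$$
for a proportion of directions $\theta_p$ that is bounded below in terms of $s$. Hence $\int_\Sigma(\lambda_1-1-s)_+^2\le C_sG$.

Let $\nu\to0$. A subsequence of the maps $P$ converges weakly in $W^{1,2}$ to an odd map $P_\infty:\Sigma\to S^2$. The integrand $(\lambda_1-1-s)_+^2$ is convex in $dP$, and $s$ is arbitrary. So (2.14) shows that $P_\infty$ is 1-Lipschitz. By Lemma 1(a),
$$4\pi\le\mathcal E(P_\infty)\le\operatorname{Area}(\Sigma)\le4\pi.$$
Thus $dP_\infty$ is a linear isometry almost everywhere, and $P_\infty$ minimizes energy among all odd Lipschitz maps to $S^2$.

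It follows that $\Delta P_\infty=-2P_\infty$ weakly. For odd test functions this is the Euler–Lagrange equation, and for even ones it holds by symmetry. Elliptic regularity gives $P_\infty\in C^1$. So $P_\infty$ is a local isometry, hence a covering of $S^2$, hence an isometry.

Every half of $\partial M$ has length $\pi$ and maps to an arc joining antipodal points. Therefore $P_\infty(\partial M)$ is a great circle, and $M$ is a hemisphere. This proves the first statement of Theorem A.

For the second, suppose that isometric fillings $M_j$ converge to $H$ in the Gromov–Hausdorff sense. Choose maps $\iota_j:M_j\to H$ whose distortion tends to zero. A subsequence of their restrictions to $S^1$ converges uniformly to an isometric embedding $S^1\to H$. Its image is the equator, since only equatorial points have a point of $H$ at distance $\pi$. After an isometry of $H$, we may assume that the limit is the identity. Then
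$$\sup_{x,\alpha}\big|d_{M_j}(x,\alpha)-|\iota_j(x)\,\alpha|\big|\to0.$$
For large $j$ in this subsequence, the first statement applies with $X=C(S^1)$ and $\Phi(x)=d_{M_j}(x,\cdot)$. Hence no sequence of fillings violating the conclusion can converge to $H$. ∎

## 3. Proof of Theorem B

We use the exact two-form underlying Ivanov's proof for discs [I]. For a smooth family of functions $f_\alpha$, $\alpha\in S^1$, it is
$$\omega=\frac1{2\pi}\int_0^{2\pi}df_\alpha\wedge d(\partial_\alpha f_\alpha)\,d\alpha.$$
If $df_\alpha=s(\alpha)\big(\cos\theta(\alpha)\,e^1+\sin\theta(\alpha)\,e^2\big)$ in an oriented orthonormal coframe, then
$$\omega=\Big(\frac1{2\pi}\int_0^{2\pi}s^2\theta'\,d\alpha\Big)\,e^1\wedge e^2.\tag{3.1}$$
For unit covectors, $\omega$ is thus the area form multiplied by the winding number of $\alpha\mapsto df_\alpha$.

We build a surface from sheets on which this winding number is $1$ and small discs on which it is $\pm3$. The integral of $\omega$ is fixed by the boundary, so discs of winding number $3$ save area and those of winding number $-3$ cost area. We arrange that the savings exceed the cost.

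### 3.1. Coordinates and a connection

Let $g$ be the round metric. Write a point of the open hemisphere as $x=(\lambda y,\lambda)\in\mathbb C\times\mathbb R$, and put
$$t=|y|^2,\qquad\lambda=(1+t)^{-1/2},\qquad w=\lambda y,\qquad z=\frac w{1+\lambda},\qquad\zeta=e^{-i\alpha}.$$
We orient $H$ by the coordinate $y=y_1+iy_2$. The function $u=\cos|x\alpha|=\operatorname{Re}(w\zeta)$ satisfies
$$|du|_g^2+u^2=1,\qquad\sqrt{1-u^2}=\tfrac12(1+\lambda)\,|\zeta^2-\bar z^2|.\tag{3.2}$$
The second identity follows from $w=2z/(1+|z|^2)$ and $1+|z|^2=2/(1+\lambda)$.

On the disc $\mathcal U=\{|y|<R\}$ define
$$\gamma=(1+t)^{1/4}\exp\Big(-\frac1{1-t/R^2}\Big),\qquad\ell=\log\gamma,\qquad\varrho=\frac{2\lambda}{1+\lambda}\,\gamma.$$
A prime on a function of $t$ denotes $d/dt$. Define
$$A=\ell_{y_1}dy_2-\ell_{y_2}dy_1,\qquad dA=F\,dy_1\wedge dy_2.$$
Then $F=4(t\ell')'=F_1-F_2$, where
$$F_1=\frac1{(1+t)^2},\qquad F_2=\frac4{R^2}\,\frac{1+t/R^2}{(1-t/R^2)^3}.$$
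Integrals of functions over $\mathcal U$ are taken with respect to $dy_1dy_2$.

**Lemma 5.** *If $R$ is large, then $I:=\int_{\mathcal U}\varrho^2(3F-|F|)>0$.*

*Proof.* We have $3F-|F|\ge2F_1-4F_2$. For $R\ge2$, the integral of $\varrho^2F_1$ over $\{|y|\le1\}$ is bounded below by a positive absolute constant. On the other hand, $\varrho^2\le4\lambda\exp(-2/(1-t/R^2))$, so
$$\int_{\mathcal U}\varrho^2F_2\le\frac C{R^2}\int_{\mathcal U}\lambda\le\frac{C'}R$$
with absolute constants $C,C'$. ∎

Fix such an $R$. All later constants may depend on it.

Introduce an angle $\phi$, and put $v=e^{i\phi}$ and $\Gamma=\gamma v$. For functions of $(y,\phi)$ define
$$\mathsf D=d_y+A\,\partial_\phi,$$
where $d_y$ is the differential in $y_1,y_2$. Since $A(\partial_{\bar y})=i\partial_{\bar y}\ell$, the Wirtinger components of $\mathsf D\Gamma$ are
$$\mathsf D_{\bar y}\Gamma=0,\qquad\mathsf D_y\Gamma=2\ell'\bar y\,\Gamma.\tag{3.3}$$

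Put $\mathcal Tb=\langle du,\mathsf Db\rangle_g+ub$. For every smooth function $\Psi(y,\phi,\alpha)$,
$$\mathcal T(\lambda\Psi)=\zeta^{-1}\mathsf D_y\Psi+\zeta\,\mathsf D_{\bar y}\Psi.\tag{3.4}$$
To see this, first suppose that $\Psi$ is independent of $\phi$. Extend $u$ and $\lambda\Psi$ homogeneously with degree one to the upper half-space. The left side is then the Euclidean inner product of their gradients. As the gradient of $u$ is $(e^{i\alpha},0)$, this is the derivative of $\Psi$ in the direction $e^{i\alpha}$. The identity is pointwise and linear in $(\Psi,d_y\Psi)$, so it remains true with $\mathsf D$ in place of $d_y$.

### 3.2. Solving the eikonal equation to second order

Define, with extension by zero outside $\mathcal U$,
$$a=\lambda\operatorname{Re}\big(\Gamma(\zeta^3-\bar z^2\zeta)\big).$$

**Lemma 6.** *There are a smooth real function $b(y,\phi,\alpha)$ and smooth fields $h(y,\phi)$, $k(y,\phi)$ of symmetric bilinear forms on $T^*H$, all vanishing for $y\notin\mathcal U$, such that*
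$$u_\varepsilon=u+\varepsilon a+\varepsilon^2b,\qquad g_\varepsilon^*=g^*+\varepsilon h+\varepsilon^2k$$
*satisfy*
$$g_\varepsilon^*(\mathsf Du_\varepsilon,\mathsf Du_\varepsilon)+u_\varepsilon^2=1+O(\varepsilon^3)\tag{3.5}$$
*uniformly. Moreover, $b=b_0+\operatorname{Re}(v^2b_2)$, where $b_0(y,\alpha)$ and $b_2(y,\alpha)$ are trigonometric polynomials in $\alpha$ with odd frequencies, and the coefficients of $b_2$ are $O(\gamma)$.*

Here $g^*$ is the dual of the round metric.

*Proof.* Expanding (3.5), we must solve
$$2\mathcal Ta+h(du,du)=0,\qquad2\mathcal Tb+q+k(du,du)=0,$$
where $q=|\mathsf Da|_g^2+a^2+2h(du,\mathsf Da)$.

We have $du=\cos\alpha\,d(\operatorname{Re}w)+\sin\alpha\,d(\operatorname{Im}w)$. Hence every real trigonometric polynomial in $\alpha$ with frequencies $0,\pm2$ equals $k(du,du)$ for a unique symmetric form $k$. We write $\equiv$ for equality modulo such polynomials.

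Let $\mathcal M$ be the algebra of smooth complex functions of $t\in[0,R^2)$ each of whose derivatives, including the function itself, is bounded by a constant times a power of $(R^2-t)^{-1}$. It contains $\lambda^{\pm1}$, $(1+\lambda)^{-1}$ and $\ell'$. Let $\mathcal A$ be the algebra generated by $\mathcal M$, $y$ and $\bar y$. It is closed under differentiation, and every element of $\gamma\mathcal A$ extends smoothly by zero.

By (3.3) and (3.4), the frequency-four term of $\mathcal Ta$ vanishes. Explicitly,
$$\mathcal Ta=\operatorname{Re}\big(\Gamma(m_2\zeta^2+m_0)\big),\qquad m_2=2\ell'\bar y-\partial_{\bar y}\bar z^2,\quad m_0=-2\ell'\bar y\bar z^2-\partial_y\bar z^2.$$
The first equation is therefore solved by
$$h(\xi,\xi)=-8\operatorname{Re}\Big(\Gamma\big(m_2\,\xi(\partial_w)^2+m_0\,|\xi(\partial_w)|^2\big)\Big).$$

The function $a$ and the real components of $\mathsf Da$ are real parts of elements of $\Gamma(\mathcal A\zeta^3+\mathcal A\zeta)$. The real components of $h(du,\cdot)$ are real parts of elements of $\Gamma(\mathcal A\zeta+\mathcal A\zeta^{-1})$. So the terms of $q$ of frequency greater than two are real parts of multiples of $\Gamma^2\zeta^6$, $\Gamma^2\zeta^4$ and $\gamma^2\zeta^4$, with coefficients in $\mathcal A$.

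The whole construction is invariant under
$$(y,\alpha,\phi)\mapsto(e^{is}y,\ \alpha+s,\ \phi+3s).$$
This determines the angular dependence of the three coefficients:
$$q\equiv\operatorname{Re}\big(\Gamma^2Q_1\zeta^6+\Gamma^2\bar y^2Q_2\zeta^4+\gamma^2y^4Q_3\zeta^4\big),\qquad Q_j\in\mathcal M.$$
Take
$$b=\lambda\operatorname{Re}\big(\Gamma^2\bar yB_1\zeta^5+\Gamma^2\bar y^3B_2\zeta^3+y^3B_3\zeta^3\big),$$
where the $B_j$ are functions of $t$. By (3.3) and (3.4), we have $2\mathcal Tb+q\equiv0$ provided that
$$B_1+tB_1'=-\tfrac12Q_1,\qquad3B_2+tB_2'=-\tfrac12Q_2-B_1'-4\ell'B_1,\qquad B_3'=-\tfrac12\gamma^2Q_3.$$
For $m\ge1$ and $Q\in\mathcal M$, the equation $mB+tB'=Q$ has the solution $B(t)=\int_0^1s^{m-1}Q(st)\,ds$, which lies in $\mathcal M$. This gives $B_1$ and $B_2$. Put $B_3(t)=\frac12\int_t^{R^2}\gamma^2Q_3$, which extends smoothly by zero.

The remaining terms have frequencies $0,\pm2$ and determine $k$. The stated form of $b$ is clear from its definition. ∎

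The formulas for $a$ and $b$, with $\Gamma=\gamma v$, make sense for all $v$ in the closed unit disc $\mathbb D$. For small $\varepsilon$ we may thus define functions on $H\times\mathbb D$ by
$$f_\alpha=\arccos u_\varepsilon.$$
They equal $|x\alpha|$ outside $\mathcal U$, and differ from it by $O(\varepsilon)$ everywhere.

Since all frequencies of $u_\varepsilon$ are odd, $f_{\alpha+\pi}=\pi-f_\alpha$. Over the compact set $\overline{\mathcal U}$, the unperturbed functions have $\alpha$-derivative at most $\max|w|<1$ in absolute value. Hence, for small $\varepsilon$, the function $\alpha\mapsto f_\alpha(x,v)$ lies in $E(S^1)$ for every $(x,v)$.

Let $g_\varepsilon$ be the metric dual to $g_\varepsilon^*$. For $|v|=1$, equation (3.5) gives
$$|\mathsf Df_\alpha|_{g_\varepsilon}=1+O(\varepsilon^3).\tag{3.6}$$
The covector $\mathsf Df_\alpha$ has winding number $1$ in $\alpha$. This is clear at the pole when $\varepsilon=0$, and follows in general by continuity.

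In the $v$-directions, (3.2) gives
$$d_vf_\alpha=-\varepsilon\varrho\,\big(\operatorname{Re}(e^{-i\Theta}dv)+O(\varepsilon)\big),\qquad e^{-i\Theta}=\zeta^3\,\frac{1-\bar z^2\zeta^{-2}}{|1-\bar z^2\zeta^{-2}|}.\tag{3.7}$$
The error is uniform on $\mathcal U\times\mathbb D$, as is its $\alpha$-derivative; here we use $\gamma\le C\varrho$. Since $|z|<1$, the angle $\Theta$ increases by $6\pi$ as $\alpha$ goes around $S^1$. Thus $d_vf_\alpha$ has winding number $3$.

### 3.3. Replacing the connection by branch points

Write $F^\pm=\max(\pm F,0)$.

**Lemma 7.** *For each $N$ one can choose finitely many distinct points $p_j\in\mathcal U$ and signs $s_j=\pm1$, with $\sum s_j=0$, such that the forms*
$$A_N=\frac1N\sum_js_j\,d\arg(y-p_j)$$
*satisfy, as $N\to\infty$,*
$$\int_{\mathcal U}\gamma\,|A_N-A|\to0,\qquad\frac{2\pi}N\sum_{s_j=\pm1}\varrho(p_j)^2\to\int_{\mathcal U}\varrho^2F^\pm.$$

*Proof.* Let $\chi$ be a radial cutoff equal to $1$ for $|y|\le R-2\eta$ and to $0$ for $|y|\ge R-\eta$, with $|d\chi|\le C/\eta$. Write $d(\chi A)=F_\eta\,dy_1\wedge dy_2$. The form $\chi A$ is compactly supported and co-closed for the Euclidean metric. Hence $\int F_\eta=0$ and
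$$\chi A=\frac1{2\pi}\int d_y\arg(y-p)\,F_\eta(p)\,dp.$$
Choose equally many points of each sign so that the measures $\frac{2\pi}N\sum_{s_j=\pm1}\delta_{p_j}$ converge weakly to $F_\eta^\pm\,dp$. The map $p\mapsto d\arg(\cdot-p)$ is continuous from $\overline{\mathcal U}$ to $L^1(\mathcal U)$. Therefore $A_N\to\chi A$ in $L^1(\mathcal U)$.

As $\eta\to0$, both $\gamma(\chi A-A)$ and $\varrho^2(F_\eta-F)$ tend to zero uniformly, since $\gamma$ vanishes to infinite order on $\partial\mathcal U$. A diagonal choice finishes the proof. ∎

### 3.4. The surface

Let $K\subset H$ be the cap $\{|y|\le R+1\}$. Form $\widehat K$ by replacing each $p_j$ with its circle of directions, using polar coordinates. Define
$$M_0=\Big\{(y,v)\in\widehat K\times\partial\mathbb D:\ v^N=\prod_j\Big(\frac{y-p_j}{|y-p_j|}\Big)^{s_j}\Big\}.$$
This is an $N$-sheeted covering of $\widehat K$, on which $d\phi=A_N$.

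Over the circle at $p_j$ lies a single circle, which $v$ maps diffeomorphically onto $\partial\mathbb D$. In particular, $M_0$ is connected. Attach the disc $\mathbb D_j=\{p_j\}\times\mathbb D$ along this circle. The orientation of $M_0$ extends over $\mathbb D_j$ as $s_j$ times the standard orientation of $\mathbb D$. Call the resulting surface $M_1$.

Because $\sum s_j=0$, there are $N$ circles over $\partial K$. Attach a copy of the closure of $H\setminus K$ to each of them. This gives a compact connected oriented surface $M$ with $N$ boundary circles. The functions $f_\alpha$ define a continuous map $\Phi:M\to E(S^1)$.

The form $\omega$ is smooth and exact on $K\times\mathbb D$. Near $\partial K$, the functions $f_\alpha$ are the unperturbed distance functions, for which $\omega$ is the round area form. Stokes' theorem, applied to the pieces of $M_1$, gives
$$\int_{M_1}\omega=N\operatorname{Area}(K).\tag{3.8}$$

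We now define a piecewise smooth, positive semidefinite metric $\mathfrak g$ on $M$ satisfying $df_\alpha^2\le\mathfrak g$ for all $\alpha$. Below, $o(N)$ refers to $N\to\infty$ with $\varepsilon$ fixed.

**Over $H\setminus\mathcal U$.** Take $\mathfrak g=g$. Over $K\setminus\mathcal U$, its area form is $\omega$.

**On the sheets over $\mathcal U$.** Put $\kappa=\gamma(A_N-A)$. This is a smooth one-form on $M_0$, up to the boundary. We have
$$df_\alpha=\mathsf Df_\alpha+(\partial_\phi f_\alpha)(A_N-A),\qquad|\partial_\phi f_\alpha|+|\partial_\phi\partial_\alpha f_\alpha|\le C\gamma.$$
By (3.6), we may take
$$\mathfrak g=(1+C\varepsilon^3)\,g_\varepsilon+C\varepsilon^{-3}\kappa^2.$$
The added term has rank at most one, so
$$dA_{\mathfrak g}\le\big(1+C\varepsilon^3+C\varepsilon^{-3/2}|\kappa|\big)\,dA_{g_\varepsilon}.$$
Equations (3.1) and (3.6), together with $\kappa\wedge\kappa=0$, give
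$$\omega=\big(1+O(\varepsilon^3+|\kappa|)\big)\,dA_{g_\varepsilon}.$$
By Lemma 7, the area of these sheets exceeds their integral of $\omega$ by at most $CN\varepsilon^3+o(N)$.

**On the discs.** By (3.7), we may take $\mathfrak g=(1+C\varepsilon)\,\varepsilon^2\varrho(p_j)^2|dv|^2$ on $\mathbb D_j$. Formula (3.1) then gives
$$\operatorname{Area}_{\mathfrak g}(\mathbb D_j)-\int_{\mathbb D_j}\omega=\pi\varepsilon^2\varrho(p_j)^2\big(1-3s_j+O(\varepsilon)\big).$$
By Lemma 7, the sum over $j$ is $-\frac12NI\varepsilon^2+O(N\varepsilon^3)+o(N)$.

Adding these contributions and using (3.8), we obtain
$$\operatorname{Area}_{\mathfrak g}(M)\le N\big(2\pi-\tfrac12I\varepsilon^2+C\varepsilon^3\big)+o(N).\tag{3.9}$$

It remains to smooth the metric. Give $M$ a smooth structure using collars of the finitely many seam circles. The form $\mathfrak g$ is smooth on each closed piece, so some smooth Riemannian metric $g_1$ dominates it everywhere. Use $g_1$ on very thin neighbourhoods of the seams over $\overline{\mathcal U}$, add a very small multiple of $g_1$ to $\mathfrak g$ elsewhere over $\mathcal U$, and interpolate by a partition of unity. This gives a smooth Riemannian metric that dominates $\mathfrak g$, is round over $H\setminus K$, and has area at most $\operatorname{Area}_{\mathfrak g}(M)+1$.

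Every $f_\alpha$ is 1-Lipschitz for this metric, and hence so is $\Phi$. Assertions 1 and 2 hold by construction, with $r=\frac12\operatorname{dist}(K,S^1)$. By Lemma 5 and (3.9), assertion 3 holds with $c=I/4$, provided $\varepsilon$ is small and $N$ is then large. ∎

## 4. Proof of Corollary C

Fix $M$, $\Phi$ and $N$ as in Theorem B.

**(1)** The current $T=\frac1N\Phi_\#[\![M]\!]$ has boundary $[\![S^1]\!]$, and
$$\mathbf M_{\rm ir}(T)\le\operatorname{Area}(M)/N<2\pi.$$
This answers [Z1, Question 1]. The polygons $S_n\subset\ell_\infty^n$ of [Z2] are the images of $S^1$ under the 1-Lipschitz maps $f\mapsto(\pi/2-f(j\pi/n))_{j=1}^n$. Pushing $T$ forward shows that their filling masses are all at most $\operatorname{Area}(M)/N$. No lower bounds for them can therefore approach $2\pi$, which answers [Z2, Question 1.1].

**(2)** The case $n=1$ is (1), so let $n\ge2$. Regard $S^n$ as a subset of $\mathbb C\times\mathbb R^{n-1}$, and let
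$$B=\{(s,b)\in\mathbb R\times\mathbb R^{n-1}:s\ge0,\ s^2+|b|^2=1\}$$
with its round metric $g_B$. Equip $M\times B$ with the warped metric $s^2g_M+g_B$. For $\xi=(s'e^{i\alpha},b')\in S^n$ with $s'\ge 0$, define
$$\Psi_\xi(x,s,b)=\arccos\big(ss'\cos f_\alpha(x)+b\cdot b'\big).$$
This is the spherical distance from $(se^{if_\alpha(x)},b)$ to $(s',b')$. Hence $\Psi:M\times B\to L^\infty(S^n)$ is 1-Lipschitz.

At a boundary point $x=\beta\in S^1$, the function $\Psi(x,s,b)$ is the distance function of the point $(se^{i\beta},b)\in S^n$. On $M\times\partial B$, the map $\Psi$ is independent of $x$, so this part contributes nothing to the boundary of the pushforward. Therefore $\frac1N\Psi_\#[\![M\times B]\!]$ bounds $[\![S^n]\!]$, and its mass is at most
$$\frac{\operatorname{Area}(M)}N\int_Bs^2<2\pi\int_Bs^2=\tfrac12\operatorname{vol}(S^{n+1}).$$
The last equality holds because the same warped product with $H$ in place of $M$ is a hemisphere of $S^{n+1}$.

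**(3)** For $0<\eta<r$, remove the $N$ round collars of width $\eta$ from $M$. The remaining surface has area less than $N$ times that of the cap of radius $\pi/2-\eta$. This cap is convex, so it embeds isometrically in $E(S^1)$. The 1-Lipschitz map $\Phi$ sends the new boundary onto $N$ copies of the boundary of the cap. ∎

**Remark.** The currents $T$ agree with the hemisphere on a fixed collar, lie within distance $C\varepsilon$ of it, and have mass at most $2\pi-c\varepsilon^2$. So for real currents and a sufficiently thin collar, the error term in [Z1, Theorem 1.2] cannot be removed, and its exponent cannot exceed $2$.
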